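\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\vv}{\varepsilon}
\def\<{\langle} \def\>{\rangle}

\title{\bf A Topological Criterion for Spectral Gap and Log-Sobolev Inequality on Loop Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $d\ge2$, $d\ne4$. Then $M$ has a Riemannian metric for which the Brownian bridge measure on the based loop space satisfies the log-Sobolev inequality if and only if $M$ is simply connected. The same criterion holds for the spectral gap. The proof has two parts. First, a defective log-Sobolev inequality holds whenever the Ricci curvature is positive on average along every long geodesic. Second, this condition can be preserved when a handle of index at least three is attached, and it can be realized on every closed simply connected manifold of dimension at least five, including those without a metric of positive scalar curvature.
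\end{abstract}

\noindent AMS Subject classification: 58J65, 60H07, 47D07, 53C21

\medskip
\noindent Key Words: Spectral gap, log-Sobolev inequality, loop space, Ricci curvature, handle decomposition.

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ and let $o\in M$. Let $\mu$ be the law of the Brownian bridge on the loop space
$$L_oM=\{\gamma\in C([0,1];M):\ \gamma_0=\gamma_1=o\},$$
and let $U_t:\R^d\to T_{\gamma_t}M$ be the horizontal lift of $\gamma$ for the Levi-Civita connection, starting from a fixed orthonormal frame. For a cylinder function
\begin{equation}\label{cyl}
F(\gamma)=f(\gamma_{s_1},\dots,\gamma_{s_l}),\qquad f\in C^\infty(M^l),\quad 0<s_1<\dots<s_l<1,
\end{equation}
put $D_hF=\sum_i\<\nabla_if,U_{s_i}h_{s_i}\>$. The gradient $DF$ represents $h\mapsto D_hF$ in $H_0^1([0,1];\R^d)$, normed by $|h|^2=\int_0^1|\dot h_t|^2\dd t$. The form $\E(F,F)=\mu(|DF|^2)$ is closable, and its closure $(\E,\D(\E))$ is a conservative symmetric Dirichlet form \cite{DR}. We ask on which manifolds one can have the Poincar\'e inequality
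\begin{equation}\label{P}
\mu(F^2)\le C\E(F,F)+\mu(F)^2,\qquad F\in\D(\E),
\end{equation}
that is, a spectral gap for the generator, or the stronger log-Sobolev inequality
\begin{equation}\label{LS}
\Ent_\mu(F^2):=\mu\Big(F^2\log\frac{F^2}{\mu(F^2)}\Big)\le C\E(F,F),\qquad F\in\D(\E).
\end{equation}

The abstract side of this question is well understood. Miclo \cite{Mi} proved the conjecture of Simon and H{\o}egh-Krohn that a symmetric, ergodic, hyperbounded Markov operator has a spectral gap. Wang \cite{W} replaced hyperboundedness by a necessary and sufficient condition, and deduced that for irreducible forms both \eqref{P} and \eqref{LS} follow from their defective versions. Moreover, $\E$ is irreducible when $M$ is simply connected. This was proved by Aida \cite{A98}, after work of Gross \cite{G93} on Lie groups. So the issue is the defective inequality
\begin{equation}\label{DLS}
\Ent_\mu(F^2)\le C_1\E(F,F)+C_2\mu(F^2),\qquad F\in\D(\E).
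\end{equation}

The log-Sobolev inequalities of Gross \cite{G91}, Aida \cite{A96} and Gong and Ma \cite{GM} contain an unbounded potential in place of $C_2$, and that of Driver and Lohrenz \cite{DL} concerns a different measure. Eberle \cite{E} showed that \eqref{P} fails for certain metrics on spheres. Chen, Li and Wu proved \eqref{P} over the non-compact hyperbolic spaces \cite{CLW1}, and a quantitative weak Poincar\'e inequality over closed simply connected manifolds of positive Ricci curvature \cite{CLW2}. Aida remarked in \cite{A15} that no closed simply connected example with a spectral gap was known. Our main result shows that, outside dimension four, the fundamental group is the only obstruction which cannot be removed by changing the metric.

\begin{thm}\label{T1}
Let $M$ be a closed connected smooth manifold of dimension $d\ge2$, $d\ne4$. The following are equivalent:
\begin{enumerate}
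\item[$(1)$] $M$ is simply connected.
\item[$(2)$] The Poincar\'e inequality \eqref{P} holds for some metric and some base point.
\item[$(3)$] The log-Sobolev inequality \eqref{LS} holds for some metric and some base point.
\item[$(4)$] There is a non-empty $C^2$-open set of smooth metrics, invariant under scaling, for each of which \eqref{LS} holds at every base point.
\end{enumerate}
\end{thm}

By the invariance under scaling, (4) covers bridges of every duration. The analysis and the topology are linked by the following condition on the metric.

\medskip
\noindent{\bf (R)} There are constants $c,C>0$ such that every unit speed geodesic $\sigma:[0,L]\to M$ satisfies
$$\int_0^L\Ric(\dot\sigma_t,\dot\sigma_t)\dd t\ge cL-C.$$

\begin{thm}\label{T2}
If a closed connected Riemannian manifold satisfies {\rm (R)}, then \eqref{DLS} holds at every base point. If it is also simply connected, then \eqref{P} and \eqref{LS} hold.
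\end{thm}

\begin{thm}\label{T3}
Every closed simply connected smooth manifold of dimension $d\ge5$ has a Riemannian metric satisfying {\rm (R)}.
\end{thm}

\paragraph{Remark 1.1.} (a) Condition (R) holds if $\Ric>0$, but pointwise positivity cannot give Theorem \ref{T1}. Indeed, the product of two K3 surfaces and certain exotic spheres have no metric even of positive scalar curvature \cite{Hi}. Theorem \ref{T1} applies to them.

(b) Condition (R) is a uniform version of the hypothesis in Ambrose's extension \cite{Am} of the Myers theorem, so it forces $\pi_1(M)$ to be finite. Theorem \ref{T3} is a converse for simply connected manifolds. The stronger condition $\Ric+\Hess f>0$ was realized on simply connected spin $5$-manifolds by Reiser and Tripaldi \cite{RT}. Our use of handles is modelled on the construction of positive scalar curvature by Gromov and Lawson \cite{GL}.

(c) By \cite{E}, ``some metric'' cannot be replaced by ``every metric'' in Theorem \ref{T1}. Theorem \ref{T2} fails if $c=0$ is allowed in (R); see Remark 5.1.

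(d) The restriction $d\ne4$ is used only for $(1)\Rightarrow(4)$. We do not know whether this implication holds for all $4$-manifolds, nor whether Theorem \ref{T3} extends to all finite fundamental groups.

\medskip
In Section 2 we work on an arbitrary closed manifold and bound the entropy of $F^2\mu$ by $\E(F,F)$ and the drift of this measure up to a fixed time $\tau<1$. In Section 3 we control that drift under (R), which proves Theorem \ref{T2}. Section 4 is purely geometric and proves Theorem \ref{T3}. Theorem \ref{T1} is deduced in Section 5.

\section{Entropy and drift}

Let $\PP$ be the law of the Brownian motion with generator $\frac12\Delta$ started at $o$. Denote its expectation by $\EE$, its filtration by $(\F_t)$ and its transition density by $p_t$. Let $b$ be the anti-development of $\gamma$, so that ${\rm d}U_t=\sum_iH_i(U_t)\circ{\rm d}b^i_t$ for the standard horizontal vector fields $H_i$. We write $R_t$ and $\Ric_t$ for the curvature tensor and the Ricci operator in the frame $U_t$, with $\Ric_tv=\sum_iR_t(v,e_i)e_i$. Let $\rho$ be the distance to $o$ and $\rho_t=\rho(\gamma_t)$. We use the standard bounds (see \cite[Chapter 5]{Hs})
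\begin{equation}\label{HK}
C^{-1}s^{-d/2}\e^{-\rho^2/(2s)}\le p_s(\cdot,o)\le Cs^{-d}\e^{-\rho^2/(3s)},\qquad 0<s\le1.
\end{equation}

In Sections 2 and 3, $F$ is a strictly positive cylinder function \eqref{cyl} with $\mu(F^2)=1$, and constants $C$ never depend on $F$. Put
$$\nu=F^2\mu,\qquad S=\Ent_\mu(F^2)<\infty,\qquad \zeta_t=\frac2F\frac{\rm d}{{\rm d}t}(DF)_t.$$
The process $\zeta$ is bounded, and we take its paths to be right-continuous step functions. For a process $X$ and an interval $J$, write $\|X\|_J^2=\nu(\int_J|X_t|^2\dd t)$. Let
$$I=\|\zeta\|_{[0,1]}^2=4\E(F,F).$$
For $t<1$, the density of $\nu$ with respect to $\PP$ on $\F_t$ is
$$Z_t=\mu(F^2|\F_t)\,\frac{p_{1-t}(\gamma_t,o)}{p_1(o,o)}.$$
Between consecutive times $s_i$, this is a smooth positive function of $t$, $\gamma_t$ and the earlier $\gamma_{s_i}$. Hence ${\rm d}Z_t=Z_t\<u_t,{\rm d}b_t\>$, where $u$ is adapted, right-continuous and bounded on compact subintervals of $[0,1)$. By the Girsanov theorem, $W_t=b_t-\int_0^tu_s\dd s$ is a $\nu$-Brownian motion on $[0,1)$. The process $u$ is F\"ollmer's drift \cite{Fo}; see \cite{Le} for its use in Gaussian functional inequalities.

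\begin{prp}\label{P21}
On every closed connected Riemannian manifold there exist $\tau\in(0,1)$ and $C>0$, independent of $F$, such that
$$S\le C\big(1+I+\|u\|^2_{[0,\tau]}\big).$$
\end{prp}

We need the integration by parts formula of Bismut \cite{Bi} and Driver \cite{Dr} (see also \cite{FM}) for functions of both $\gamma$ and $b$. We recall the argument in order to fix the signs.

\begin{lem}\label{L22}
Let $h$ be an adapted $\R^d$-valued process with $h_0=0$ and bounded derivative, and put
$$k_t=\dot h_t+\tfrac12\Ric_th_t,\quad \omega_t=\int_0^tR_s(\circ{\rm d}b_s,h_s),\quad \beta_t=\int_0^t(k_s\dd s-\omega_s\dd b_s).$$
Let $Z$ be a cylinder function, let $\xi=\int_0^1w\dd b$ for a deterministic real step function $w$, and let $\Gamma\in C^1(\R^d)$ have bounded gradient. Then
$$\EE\Big[\Gamma(\xi)D_hZ+Z\Big\<\nabla\Gamma(\xi),\int_0^1w\dd\beta\Big\>\Big]=\EE\Big[Z\,\Gamma(\xi)\int_0^1\<k,{\rm d}b\>\Big].$$
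\end{lem}

\begin{proof}
As $\omega$ is skew-symmetric, $b^\vv_t=\int_0^t\e^{-\vv\omega_s}({\rm d}b_s+\vv k_s\dd s)$ is a Brownian motion under $G^\vv\PP$, where
$$G^\vv=\exp\Big(-\vv\int_0^1\<k,{\rm d}b\>-\frac{\vv^2}2\int_0^1|k|^2\dd t\Big).$$
Let $U^\vv$ and $\gamma^\vv$ be the development of $b^\vv$. Then $\EE[G^\vv Z(\gamma^\vv)\Gamma(\int w\dd b^\vv)]$ does not depend on $\vv$.

The coefficients of the It\^o equation for $U^\vv$ are uniformly Lipschitz in $U$. Their $\vv$-derivatives are bounded by polynomials in $|\omega|$, which has all moments. So $U^\vv$ is differentiable at $\vv=0$ in every $L^p$. Let $\theta$ and $\varpi$ be the values of the canonical form and of the connection form on the derivative. The structure equations give the linear system
$${\rm d}\theta={\rm d}\beta+\varpi\circ{\rm d}b,\qquad {\rm d}\varpi=R(\circ{\rm d}b,\theta),\qquad \theta_0=0,\ \varpi_0=0.$$
Since $\omega\circ{\rm d}b=\omega\dd b-\frac12\Ric h\dd t$, its solution is $(h,\omega)$. Thus the derivative of $\gamma_t^\vv$ is $U_th_t$, and differentiating the expectation at $\vv=0$ proves the formula.
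\end{proof}

\begin{lem}\label{L23}
$(1)$ For $0\le t<1$,
\begin{equation}\label{AP}
\|u\|_{[0,t]}^2+\frac{\nu(\rho_t^2)}{1-t}\le C\Big(1+S+\log\frac1{1-t}\Big).
\end{equation}
$(2)$ For $0\le s<t<1$,
\begin{equation}\label{F1}
u_s=\nu\Big(u_t+\zeta_s-\zeta_t-\frac12\int_s^t\Ric_ru_r\dd r\,\Big|\,\F_s\Big).
\end{equation}
$(3)$ Let $\varphi$ be a continuous piecewise linear function on $[0,1]$ which vanishes at $0$ and near $1$. Put
$$\xi=\int_0^1\dot\varphi\dd b,\quad G=\int_0^1\dot\varphi\,\zeta\dd t,\quad Q=\int_0^1\varphi\Ric\dd b,\quad \omega^i_t=\int_0^t\varphi\, R(\circ{\rm d}b,e_i),$$
$$\Theta_i=e_i\int_0^1\dot\varphi^2\dd t+\frac12\int_0^1\varphi\dot\varphi\Ric e_i\dd t-\int_0^1\dot\varphi\,\omega^i\dd b.$$
Then, for every $\Psi\in C^1(\R^d;\R^d)$ with bounded derivative,
\begin{equation}\label{F2}
\nu\big(\<\Psi(\xi),\,\xi+\tfrac12Q-G\>\big)=\sum_{i=1}^d\nu\big(\<\nabla\Psi^i(\xi),\Theta_i\>\big).
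\end{equation}
\end{lem}

\begin{proof}
Since $\log Z_t=\int_0^t\<u,{\rm d}W\>+\frac12\int_0^t|u|^2\dd s$, the Jensen inequality gives
\begin{equation}\label{EN}
\tfrac12\|u\|_{[0,t]}^2=\nu(\log Z_t)\le S+\nu\big(\log p_{1-t}(\gamma_t,o)\big)-\log p_1(o,o),
\end{equation}
with equality for $t\ge s_l$. The upper bound in \eqref{HK} now yields (1).

Suppose that $h$ and $w$ vanish on $[t_*,1]$, where $s_l<t_*<1$. Then $Z_{t_*}$ is a cylinder function and $D_hZ_{t_*}=Z_{t_*}\int_0^1\<\zeta,\dot h\>\dd t$. So Lemma \ref{L22} reads
\begin{equation}\label{IBP}
\nu\Big(\Gamma(\xi)\Big[\int_0^1\<k,{\rm d}b\>-\int_0^1\<\zeta,\dot h\>\dd t\Big]\Big)=\nu\Big(\Big\<\nabla\Gamma(\xi),\int_0^1w\dd\beta\Big\>\Big).
\end{equation}
For (2), take $\Gamma=1$ and $\dot h=\delta^{-1}(1_{[s,s+\delta]}-1_{[t,t+\delta]})1_Ae_i$ with $A\in\F_s$, substitute ${\rm d}b={\rm d}W+u\dd t$, and let $\delta\downarrow0$. For (3), take $h=\varphi e_i$, $w=\dot\varphi$, $\Gamma=\Psi^i$, and sum over $i$.
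\end{proof}

The drift is not square integrable up to time $1$. The next lemma subtracts its singular part. As in \cite{GM}, the Hardy inequality handles the factor $(1-t)^{-1}$.

\begin{lem}\label{L24}
$S\le C\big(1+I+\|(\rho_t+1-t)u_t\|_{[0,1)}^2\big)$.
\end{lem}

\begin{proof}
Fix $V\in C^\infty(M)$ with $V\ge\rho^2/2$ everywhere and $V=\rho^2/2$ near $o$. Then
\begin{equation}\label{V}
\big|V-\tfrac12|\nabla V|^2\big|\le CV^2,\quad |\Delta V-d|\le CV,\quad |\nabla V|+|{\rm Id}-\Hess V|\le C\rho.
\end{equation}
Write $V_t=V(\gamma_t)$ and $Y_t=U_t^{-1}\nabla V(\gamma_t)$. For $t\ge s_l$, the equality in \eqref{EN}, the lower bound in \eqref{HK} and It\^o's formula give
\begin{align*}
S&\le C+\frac12\|u\|^2_{[0,t]}+\frac d2\log(1-t)+\frac{\nu(V_t)}{1-t}\\
&=C+\nu\int_0^t\Big(\frac12\Big|u_s+\frac{Y_s}{1-s}\Big|^2+\frac{V_s-\frac12|Y_s|^2}{(1-s)^2}+\frac{\Delta V(\gamma_s)-d}{2(1-s)}\Big)\dd s.
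\end{align*}
Therefore, by \eqref{V},
\begin{equation}\label{S1}
S\le C\Big(1+\Big\|u_s+\frac{Y_s}{1-s}\Big\|_{[0,1)}^2+\Big\|\frac{V_s}{1-s}\Big\|_{[0,1)}^2\Big).
\end{equation}

Let $\HH_sX=(1-s)^{-1}\int_s^1X_t\dd t$. The Hardy inequality says that $\|\HH X\|_{[0,1)}\le2\|X\|_{[0,1)}$. Applying \eqref{AP} on dyadic intervals shows that $\nu(\int_0^1|u|\dd t)<\infty$. So we may average \eqref{F1} over $t\in(s,1)$ and obtain
$$u_s=\nu\Big(\zeta_s+\HH_s\big[u_t-\zeta_t-\tfrac12(1-t)\Ric_tu_t\big]\,\Big|\,\F_s\Big).$$
Next, ${\rm d}Y_t=B_t\dd b_t+c_t\dd t$, where $B_t$ is $\Hess V$ in the frame $U_t$ and $|c_t|\le C$. Both $Y_t$ and $V_t$ are bounded and tend to $0$ as $t\uparrow1$, $\nu$-a.s. Hence
\begin{align*}
\frac{Y_s}{1-s}&=-\nu\big(\HH_s[Bu+c]\,\big|\,\F_s\big),\\
\frac{V_s}{1-s}&=-\nu\big(\HH_s[\<Y,u\>+\tfrac12\Delta V(\gamma)]\,\big|\,\F_s\big).
\end{align*}
In the resulting expressions for $u_s+Y_s/(1-s)$ and $V_s/(1-s)$, the drift occurs only through $({\rm Id}-B_t)u_t$, $(1-t)\Ric_tu_t$ and $\<Y_t,u_t\>$. By \eqref{V}, each is at most $C(\rho_t+1-t)|u_t|$ in norm. The conditional Jensen inequality, the Hardy inequality and \eqref{S1} finish the proof.
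\end{proof}

\begin{proof}[Proof of Proposition \ref{P21}]
For $j\ge1$, put $\vv_j=2^{-j}$, $J_j=[1-2\vv_j,1-\vv_j]$, and
$$X_j=\vv_j^{-1/2}\int_{J_j}{\rm d}b,\qquad L_j=\vv_j^{-1/4},\qquad I_j=\|\zeta\|^2_{J_j\cup J_{j+1}}.$$
Then $\sum_jI_j\le2I$. Constants in this proof do not depend on the indices $j,n$. By \eqref{AP},
\begin{equation}\label{APj}
\|u\|^2_{J_j\cup J_{j+1}}\le C(S+j),\qquad \nu(\rho_t^2)\le C\vv_j(S+j)\quad(t\in J_j).
\end{equation}

(a) Apply Lemma \ref{L23}(3) with $\dot\varphi=\vv_j^{-1/2}(1_{J_j}-2\cdot1_{J_{j+1}})$. Then $\varphi$ is supported in $J_j\cup J_{j+1}$, $0\le\varphi\le\vv_j^{1/2}$, $\int\dot\varphi^2=3$, and
$$\xi=\xi_j:=X_j-\sqrt2X_{j+1}.$$
Substitute ${\rm d}b={\rm d}W+u\dd t$, and note that the Stratonovich correction in $\omega^i$ is at most $C\int\varphi\dd t$. From \eqref{APj} we get
$$\nu(|\xi_j|^2)\le C(S+j),\quad \nu(|G|^2)\le3I_j,\quad \nu(|Q|^2)+\sup_t\nu(|\omega_t^i|^2)\le C\vv_j^2(S+j).$$
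The It\^o isometry and the Cauchy--Schwarz inequality then give
$$\nu(|\Theta_i-3e_i|)\le C\vv_j+C\|\dot\varphi\,\omega^i\|_{[0,1]}\big(1+\|u\|_{J_j\cup J_{j+1}}\big)\le C\vv_j(S+j).$$
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. The map $\Psi(x)=\chi(|x|/L_j)x$ satisfies
$$(|x|-L_j)^+\le|\Psi(x)|,\quad |\Psi(x)|^2\le\<\Psi(x),x\>,\quad |\nabla\Psi(x)|\le C1_{\{|x|\ge L_j/2\}}.$$
So \eqref{F2} implies
$$\nu(|\Psi(\xi_j)|^2)\le\nu\big(|\Psi(\xi_j)|\,|G-\tfrac12Q|\big)+C\nu(|\xi_j|\ge L_j/2)+C\vv_j(S+j).$$
By the Young and Chebyshev inequalities, $z_j:=\|(|\xi_j|-L_j)^+\|_{L^2(\nu)}$ satisfies
\begin{equation}\label{zj}
z_j^2\le C\big(I_j+\vv_j^{1/2}(S+j)\big).
\end{equation}

(b) Let $x_j=\|(|X_j|-3L_j)^+\|_{L^2(\nu)}$. Since $X_{j+1}=(X_j-\xi_j)/\sqrt2$ and $4L_j/\sqrt2\le3L_{j+1}$, we have $x_{j+1}\le(x_j+z_j)/\sqrt2$. Also $x_n^2\le\nu(|X_n|^2)\le2d+2\|u\|_{J_n}^2$. Iterating and using \eqref{zj}, we obtain for every $n\ge1$
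\begin{equation}\label{xj}
\sum_{j\ge n}x_j^2\le C\Big(x_n^2+\sum_{j\ge n}z_j^2\Big)\le C\big(1+I+\vv_n^{1/2}S+\|u\|^2_{J_n}\big).
\end{equation}

(c) For $s\in J_j$, average \eqref{F1} over $t\in J_{j+1}$. The increment of $W$ over $J_{j+1}$ has conditional mean zero. Hence $|u_s|\le3\vv_{j+1}^{-3/4}+\nu(\eta_s|\F_s)$, where
$$\eta_s=\frac{(|X_{j+1}|-3L_{j+1})^+}{\vv_{j+1}^{1/2}}+|\zeta_s|+\frac1{\vv_{j+1}}\int_{J_{j+1}}|\zeta|\dd t+C\int_{J_j\cup J_{j+1}}|u|\dd t.$$
By \eqref{APj},
\begin{align*}
\|\eta\|_{J_j}^2&\le C\big(x_{j+1}^2+I_j+\vv_j^2(S+j)\big),\\
\vv_{j+1}^{-3/2}\|\rho_t+1-t\|_{J_j}^2&\le C\vv_j^{1/2}(S+j).
\end{align*}
Since $\rho$ is bounded, it follows that
$$\|(\rho_t+1-t)u_t\|^2_{J_j}\le C\big(x_{j+1}^2+I_j+\vv_j^{1/2}(S+j)\big).$$
Summing over $j>n$ and using \eqref{xj} and Lemma \ref{L24}, we arrive at
$$S\le C\big(1+I+\vv_n^{1/2}S+\|u\|^2_{[0,1-\vv_n]}\big).$$
Choose $n$ with $C\vv_n^{1/2}\le\frac12$ and take $\tau=1-\vv_n$.
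\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $\tau$ be as in Proposition \ref{P21}. Put $\tau'=(1+\tau)/2$ and $\varphi(t)=(t\wedge(\tau'-t))^+$. In this section $\|\cdot\|$ stands for $\|\cdot\|_{[0,\tau']}$, and unmarked integrals are over $[0,\tau']$. Let
$$a_t=\nu(\zeta_t|\F_t),\qquad m_t=u_t-a_t,\qquad \Lambda=1+I+\sqrt{(1+I)S}.$$
By \eqref{F1}, $N_t=m_t-\frac12\int_0^t\Ric_su_s\dd s$ is a $\nu$-martingale on $[0,1)$, bounded on compact subintervals. The martingale representation property is preserved by an equivalent change of measure, so
\begin{equation}\label{dm}
{\rm d}m_t=K_t\dd W_t+\tfrac12\Ric_tu_t\dd t
\end{equation}
for an adapted matrix-valued process $K$. We have $\|K\|^2\le\nu(|N_t|^2)$ for $t\ge\tau'$. Averaging over $t\in[\tau',(1+\tau')/2]$ and using \eqref{AP}, we get the last of the bounds
\begin{equation}\label{crude}
\|a\|^2\le I,\qquad \|u\|^2\le C(1+S),\qquad \|K\|^2\le C(1+I+S).
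\end{equation}
In particular, $(1+\|a\|)(\|u\|+\|m\|+\|K\|)\le C\Lambda$.

\medskip
{\bf (a) The Ricci curvature along the drift.} We show that
\begin{equation}\label{Myers}
\nu\int\varphi^2\<\Ric m,m\>\dd t\le C\Lambda.
\end{equation}
The argument is a stochastic version of taking the trace of the second variation in the proof of the Myers theorem. Let $\tilde Q_t=\int_0^t\varphi\Ric\circ{\rm d}b$. Then $-\sum_i\<e_i,\omega_t^iv\>=\<\tilde Q_t,v\>$ for $v\in\R^d$. So \eqref{F2} with $\Psi(x)=x$ yields
\begin{equation}\label{tr}
\nu\big(\<\xi,\xi+\tfrac12Q-G\>\big)\le C+\nu\int\dot\varphi\<\tilde Q,u\>\dd t.
\end{equation}
Put $A_t=\int_0^t\varphi\Ric u\dd s$. Both $\tilde Q_t-A_t$ and $Q-A_{\tau'}$ have $L^2(\nu)$-norm at most $C$. Thus the left side of \eqref{tr} is at least
$$-\tfrac14\nu\big(|\tfrac12Q-G|^2\big)\ge-\tfrac18\nu(|A_{\tau'}|^2)-C(1+I).$$
By \eqref{crude}, the right side is at most $C\Lambda+\nu\int\dot\varphi\<A,m\>\dd t$. Since $\varphi(0)=\varphi(\tau')=0$, It\^o's formula and \eqref{dm} give
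\begin{align*}
\nu\int\dot\varphi\<A,m\>\dd t&=-\nu\int\varphi^2\<\Ric u,m\>\dd t-\frac12\nu\int\<A,\varphi\Ric u\>\dd t\\
&=-\nu\int\varphi^2\<\Ric u,m\>\dd t-\frac14\nu(|A_{\tau'}|^2).
\end{align*}
Hence $\nu\int\varphi^2\<\Ric u,m\>\dd t\le C\Lambda$. As $\|a\|\,\|m\|\le C\Lambda$, this proves \eqref{Myers}.

\medskip
{\bf (b) Averaging along geodesics.} Let $\sigma^v$ be the geodesic with initial velocity $v$, and let $\mathcal X$ be the generator of the geodesic flow on $TM$. By (R), there are $L,\kappa>0$ such that $\int_0^L\Ric(\dot\sigma^v,\dot\sigma^v)\dd s\ge\kappa L$ for all unit vectors $v$. For such $v$, define
$$\psi(v)=\int_0^L\Big(1-\frac sL\Big)\Ric(\dot\sigma_s^v,\dot\sigma_s^v)\dd s.$$
Integration by parts shows that $\Ric(v,v)+\mathcal X\psi(v)\ge\kappa$. With $\chi$ as in Section 2 and a parameter $\lambda\ge1$, define a smooth function of an orthonormal frame $U$ and $x\in\R^d$ by
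$$\Phi(U,x)=\chi(|x|/\lambda)\,|x|\,\psi(Ux/|x|).$$
The flow of $\sum_ix^iH_i$ moves $Ux$ along the geodesic flow. Therefore
\begin{equation}\label{cob}
\Ric(Ux,Ux)+\sum_ix^iH_i\Phi(U,x)\ge\kappa|x|^2-C\lambda^2.
\end{equation}
Here and below, $C$ does not depend on $\lambda$. By homogeneity,
$$|\Phi|+|H_i\Phi|+|H_i^2\Phi|\le C|x|,\qquad |\partial_x\Phi|+|\partial_xH_i\Phi|\le C,\qquad |\partial_x^2\Phi|\le C/\lambda.$$
By \eqref{dm}, the drift of $\Phi(U_t,m_t)$ under $\nu$ is
\begin{align*}
&\sum_i(m^i+a^i)H_i\Phi+\frac12\sum_iH_i^2\Phi+\frac12\<\partial_x\Phi,\Ric u\>\\
&\qquad+\sum_{i,j}K^{ji}\partial_{x^j}H_i\Phi+\frac12{\rm tr}\big(KK^*\partial_x^2\Phi\big).
\end{align*}
The process $\varphi^2\Phi(U,m)$ vanishes at $0$ and $\tau'$. Taking expectations in It\^o's formula for it and using \eqref{crude}, we find
\begin{align*}
\Big|\nu\int\varphi^2\sum_im^iH_i\Phi(U,m)\dd t\Big|
&\le C\Big((1+\|a\|)\|m\|+\|u\|+\|K\|+\frac{\|K\|^2}\lambda\Big)\\
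&\le C\Big(\Lambda+\frac S\lambda\Big).
\end{align*}
Adding \eqref{Myers} and using \eqref{cob} and $\|a\|^2\le I$, we obtain
\begin{equation}\label{bulk}
\|\varphi u\|^2\le C\big(\Lambda+\lambda^2+S/\lambda\big).
\end{equation}

\medskip
{\bf (c) The defective inequality.} Let $0<\delta\le\tau/2$. For $s\le\delta$, average \eqref{F1} over $t\in[\delta,2\delta]$. This gives
$$\|u\|_{[0,\delta]}\le\|u\|_{[\delta,2\delta]}+2\sqrt I+C\delta\|u\|_{[0,2\delta]},$$
with $C$ independent of $\delta$. Fix $\delta$ with $C\delta\le\frac12$. Since $\varphi$ is bounded away from zero on $[\delta,\tau]$, we get $\|u\|^2_{[0,\tau]}\le C(I+\|\varphi u\|^2)$. So Proposition \ref{P21} and \eqref{bulk} imply
$$S\le C\Big(1+I+\sqrt{(1+I)S}+\lambda^2+S/\lambda\Big).$$
Fixing $\lambda$ large, we conclude that $S\le C(1+I)$. By homogeneity, this is \eqref{DLS} for strictly positive cylinder functions. For an arbitrary cylinder function $F$, apply it to $\sqrt{F^2+\vv}$ and let $\vv\downarrow0$. Density and the Fatou lemma extend it to $\D(\E)$.

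\medskip
{\bf (d) The tight inequalities.} If $\mu(F^2)=1$, then $\Ent_\mu(F^2)\ge-2\log\mu(|F|)$ by the Jensen inequality. So \eqref{DLS} shows that either $C_1\E(F,F)\ge1$ or $\mu(|F|)^2\ge\e^{-C_2-1}$. Therefore
$$\mu(F^2)\le C_1\E(F,F)+\e^{C_2+1}\mu(|F|)^2,\qquad F\in\D(\E).$$
By \cite[Corollary 1.2]{W}, this defective Poincar\'e inequality implies \eqref{P} for any conservative irreducible symmetric Dirichlet form. If $M$ is simply connected, then $\E(F,F)=0$ only for constant $F$, by \cite{A98}. Hence \eqref{P} holds. Finally, let $\hat F=F-\mu(F)$. Rothaus' inequality \cite{Ro}
$$\Ent_\mu(F^2)\le\Ent_\mu(\hat F^2)+2\mu(\hat F^2),$$
combined with \eqref{DLS} and \eqref{P}, gives \eqref{LS}. \qed

\section{Handles and Ricci curvature along geodesics}

In this section $N$ is a compact Riemannian manifold, possibly with boundary. Geodesics are solutions of the geodesic equation and have unit speed unless stated otherwise. A geodesic in $N$ is \emph{complete} if it is defined, and stays in $N$, for all real times. We abbreviate $\Ric(\dot\sigma,\dot\sigma)$ to $\Ric$ under integrals.

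We call $N$ \emph{admissible} if (R) holds for the geodesics contained in $N$ and $\partial N$ is convex. Convex means that the second fundamental form is non-negative, with the sign for which a Euclidean ball is convex. Admissibility is invariant under scaling.

\begin{prp}\label{P41}
Let $N$ be admissible of dimension $d$, and let $N'$ be obtained from $N$ by attaching a handle $D^k\times D^{d-k}$ with $3\le k\le d$. Then $N'$ has an admissible metric.
\end{prp}

The idea is that a geodesic loses only a bounded amount of integrated curvature during each visit to the old manifold. We shape the handle so that each visit to it gains more than this.

\begin{lem}\label{L42}
$(1)$ If every complete geodesic in $N$ satisfies $\int_0^T\Ric\dd t>0$ for some $T>0$, which may depend on the geodesic, then $N$ satisfies {\rm (R)}.

$(2)$ Condition {\rm (R)} is $C^2$-open in the metric. In particular, an admissible metric can be perturbed to an admissible metric with strictly convex boundary.
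\end{lem}

\begin{proof}
Extend $N$ to a closed Riemannian manifold. Let $E_L$ be the compact set of unit vectors whose geodesic stays in $N$ during $[-L,L]$, and let $E=\bigcap_LE_L$.

(1) By compactness, there are $\delta,T_0>0$ such that each vector in $E$ admits $T\in(0,T_0]$ with $\int_0^T\Ric\dd t\ge\delta$. Since $E$ is invariant under the geodesic flow, we can concatenate such intervals and get
$$\int_0^L\Ric\dd t\ge\delta(L/T_0-1)-T_0\|\Ric\|_\infty\quad\text{on }E.$$
Choose $L_0$ for which the right side is at least $2$. By compactness again, $\int_0^{L_0}\Ric\dd t\ge1$ on $E_{L_1}$ for some $L_1\ge L_0$. (If $E$ is empty, so is $E_{L_1}$ for large $L_1$.) Given a geodesic segment in $N$, discard a piece of length $L_1$ at each end and cut the rest into pieces of length $L_0$ and one shorter piece. This proves (R).

(2) By compactness and subdivision, (R) holds if and only if, for some $L_0$, all geodesics of length $L_0$ in $N$ have $\int\Ric\dd t>0$. If metrics violating this for a given $L_0$ converge in $C^2$, then a subsequence of the offending geodesics converges to one for the limit metric. So (R) is open. For the last assertion, multiply the metric by $\e^{2\vv w}$, where $w$ vanishes on $\partial N$ and has outward normal derivative $1$.
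\end{proof}

\begin{lem}\label{L43}
Let $k\ge3$ and $0<\vv<\frac1{10}$. There is a metric on $D^k$ with $\Ric\ge0$, equal near the boundary to a product of the unit sphere $S^{k-1}$ with an interval, in which every maximal geodesic is of one of two types:
\begin{enumerate}
\item[{\rm (i)}] a closed geodesic along which $\Ric=k-2$;
\item[{\rm (ii)}] a segment from boundary to boundary, of length at least $20$, along which $\int\Ric\dd t\ge1/(64\vv)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the metric ${\rm d}s^2+f(s)^2g_{S^{k-1}}$, where $f$ is smooth and concave, and
\begin{itemize}
\item $f(s)=\vv\sin(s/\vv)$ for $0\le s\le\pi\vv/3$;
\item $f'>0$ where $f<1$, and $f'\le\vv$ where $f\ge\vv$;
\item $f=1$ on a final interval of length $1/\vv$.
\end{itemize}
Such a function exists because $f(\pi\vv/3)<\vv$. Along a geodesic, the spherical component of the velocity has norm $\ell/f$ for a constant $\ell\in[0,1]$. Thus $\dot s^2=1-\ell^2/f^2$, and
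$$\Ric=-(k-1)\frac{f''}f\dot s^2+\Big((k-2)\frac{1-f'^2}{f^2}-\frac{f''}f\Big)\frac{\ell^2}{f^2}\ge(1-f'^2)\frac{\ell^2}{f^4}\ge0.$$
If $\ell=1$, the geodesic is a great circle in a slice of the cylinder $\{f=1\}$, and so is of type (i). If $\ell<1$, it enters through the boundary, descends until $f=\ell$, and returns to the boundary. It crosses the cylinder twice, so its length is at least $2/\vv\ge20$. There are three cases.

If $\ell\ge\frac12$, the cylinder contributes at least $1/(2\vv)$ to the integral.

If $\vv/2\le\ell\le\frac12$, put $f_0=\ell\vee\vv$, so that $f_0\le(2\ell)\wedge\frac12$. The geodesic spends time at least $f_0/\vv$ in $\{f_0\le f\le2f_0\}$, where $\Ric\ge\ell^2/(32f_0^4)\ge1/(128f_0^2)$. This contributes at least $1/(64\vv)$.

If $\ell\le\vv/2$, the geodesic crosses $\{\pi\vv/6\le s\le\pi\vv/3\}$, where $\Ric=(k-1)/\vv^2$. This contributes at least $1/\vv$.
\end{proof}

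\begin{proof}[Proof of Proposition \ref{P41}]
By Lemma \ref{L42}(2), we may assume that $\Sigma=\partial N$ is strictly convex. Write points of $\R^{d-k+1}$ as $z=(x,y)\in\R\times\R^{d-k}$. Identify $D^{d-k}$ radially with the spherical cap
$$B=\{z:\ |z|=1,\ x\ge-\tfrac12\},$$
which is a point if $k=d$. The attaching region is then $T=S^{k-1}\times B\subset\Sigma$.

\medskip
(a) \emph{A collar which is standard over $T$.} Choose smooth non-negative symmetric $2$-tensors $q_0,q_1$ on $\Sigma$ such that
$$q_0=g_{S^{k-1}},\quad q_1=g_B\quad\text{on }T,\qquad q_1>0\quad\text{on }\Sigma\setminus T.$$
To obtain them, extend $g_{S^{k-1}}$ and $g_B$ by a cut-off in a slightly larger tube, and add to the second tensor a metric multiplied by a non-negative function vanishing exactly on $T$. Then $q_0+q_1>0$. After scaling $N$, the induced metric $g_0$ on $\Sigma$ satisfies $g_0<q_0+q_1$.

Near $\Sigma$, the metric of $N$ is ${\rm d}r^2+g_r$ with $r\le0$ and $\partial_rg_r>0$. We extend the family $g_r$ smoothly to $r\in[0,\infty)$ so that
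\begin{equation}\label{collar}
\partial_rg_r>0\quad(r<1),\qquad g_r=q_0+r^2q_1\quad(r\ge1).
\end{equation}
To do so, let $\tilde g_r$ be any smooth extension to small $r>0$. Let $\chi_0,\chi_1$ be cut-off functions equal to $1$ near $r=0$ and $r=1$ respectively. Take their supports so small that $\partial_r\tilde g_r>0$ on the support of $\chi_0$ and
$$q:=q_0+q_1-g_0-\int_0^1(\chi_0\partial_r\tilde g_r+2r\chi_1q_1)\dd r>0.$$
Let $\chi_2\in C^\infty(\R)$ be positive on $(0,1)$, zero elsewhere, and of integral $1$. Then \eqref{collar} is achieved by setting
$$\partial_rg_r=\chi_0\partial_r\tilde g_r+2r\chi_1q_1+\chi_2q,\qquad 0\le r\le1.$$

Let $\hat N=N\cup(\Sigma\times[0,\infty))$ carry the resulting metric. In the coordinates $z=r\theta$, $\theta\in B$, the region $T\times[1,\infty)$ is the Riemannian product of the unit sphere $S^{k-1}$ with the Euclidean set
$$\Gamma=\{z=(x,y):\ |z|\ge1,\ x\ge-|z|/2\}.$$
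Since $\Hess r=\frac12\partial_rg_r\ge0$, the function $r^+$, extended by zero on $N$, is convex along geodesics. It is therefore constant along every bounded complete geodesic of $\hat N$. If the constant is zero, the geodesic lies in $N$. If it is positive, then $\partial_rg_r$ vanishes on the velocity. By \eqref{collar}, the geodesic is then a great circle in some $S^{k-1}\times\{z\}$ with $z\in\Gamma$, and $\Ric=k-2>0$ along it. By Lemma \ref{L42}(1), there are $c_0,C_0>0$ such that
\begin{equation}\label{loss}
\int_0^L\Ric\dd t\ge c_0L-C_0
\end{equation}
for every geodesic segment of length $L$ in $\{r^+\le11\}$.

\medskip
(b) \emph{Attaching the handle.} Let $\alpha$ be a concave non-decreasing function on $[-10,\infty)$, smooth for $x>-10$, with $\alpha(x)=\sqrt{100-x^2}$ for $x\le-1$ and $\alpha(x)=\alpha_0\in[\sqrt{99},10]$ for $x\ge0$. The set
$$\Omega=\{(x,y):\ -10\le x\le2,\ |y|\le\alpha(x)\}$$
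is convex, and it coincides with the ball $\{|z|\le10\}$ near $\partial\Gamma$. Put
$$N_0=\big(\{r^+\le10\}\setminus(S^{k-1}\times\Gamma)\big)\cup\big(S^{k-1}\times(\Gamma\cap\Omega)\big)\subset\{r^+\le11\}.$$
This compact manifold with corners is $N$ together with the region under a graph over $\Sigma$. It ends with the Riemannian product
$$S^{k-1}\times[1,2]\times\{|y|\le\alpha_0\}.$$
Projection along the $r$-lines identifies the face $\{x=2\}$ with $S^{k-1}\times B'$, where $B'\subset B$ is a concentric cap, by a radial map in the second factor.

Glue the Riemannian product $D^k\times\{|y|\le\alpha_0\}$ to this face. Here $D^k$ has the metric of Lemma \ref{L43}, with $\vv$ so small that
\begin{equation}\label{gain}
\frac1{64\sqrt2\,\vv}\ge C_0+1.
\end{equation}
This is possible because $C_0$ does not depend on $\vv$. The attaching map is isotopic to the given one, so the result is diffeomorphic to $N'$. Its metric and boundary are smooth. Locally, the boundary is a piece of $\{r=10\}$, of $S^{k-1}\times\partial\Omega$, or of $D^k\times\{|y|=\alpha_0\}$. Hence it is convex.

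\medskip
(c) \emph{Verification of {\rm (R)}.} Let $\sigma$ be a complete geodesic in $N'$. By an excursion we mean its restriction to a component of $\{t:\sigma_t\notin N_0\}$. During an excursion, $\sigma=(\sigma^1,\sigma^2)$, where $\sigma^1$ is a constant speed geodesic of $D^k$ and $\sigma^2$ is an affine path in $\{|y|\le\alpha_0\}$.

If some excursion has infinite duration, then $\sigma^2$ is constant and $\sigma^1$ is of type (i). So $\sigma$ is closed, and $\Ric>0$ along it.

Suppose that all excursions have finite duration. In each of them, $\sigma^1$ is of type (ii) and has length at least $20$, while $\sigma^2$ has length at most $2\alpha_0\le20$. So $\sigma^1$ has speed at least $1/\sqrt2$. By Lemma \ref{L43} and \eqref{gain}, the excursion contributes at least $C_0+1$ to $\int\Ric\dd t$. By \eqref{loss}, the stay in $N_0$ between two consecutive excursions contributes at least $-C_0$. If there are infinitely many excursions in positive time, it follows that $\sup_{L>0}\int_0^L\Ric\dd t=\infty$. If there are finitely many, then $\sigma$ eventually stays in $N_0$, and \eqref{loss} gives the same conclusion.

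Thus Lemma \ref{L42}(1) applies, and $N'$ is admissible.
\end{proof}

Lemma \ref{L43} uses the positive curvature of $S^{k-1}$, so handles of index two need a different treatment. We deal with all of them at once, using two known families of $4$-manifolds. Each member consists of $D^4$ and $n$ handles of index two.

\begin{itemize}
\item For $n\ge0$, the Gibbons--Hawking space with $n+1$ centres is Ricci-flat and asymptotically locally Euclidean \cite{GH,Kr}. Truncating it at a large radius gives a compact manifold with strictly convex boundary. This manifold is the linear plumbing of $n$ disc bundles of Euler number $-2$ over $S^2$ (a ball if $n=0$), and it is spin.
\item For $n\ge1$, the complement of an open ball in the connected sum of $n$ copies of $\mathbb{CP}^2$ has a metric with $\Ric>0$ and round, strictly convex boundary. The case $n=1$ is due to Perelman \cite{Pe}. Burdick \cite{Bu} proved that the existence of such a metric, called a core metric, is preserved by connected sums in dimensions at least four. These manifolds are not spin.
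\end{itemize}

\begin{lem}\label{L44}
If $d\ge5$ and $N$ is obtained from $D^d$ by attaching $n\ge0$ handles of index two, then $N$ has an admissible metric.
\end{lem}

\begin{proof}
All links of $n$ circles in $S^{d-1}$ are isotopic, since $d-1\ge4$. So $N$ is a boundary connected sum of $n$ disc bundles over $S^2$. As $\pi_1(SO(d-2))=\mathbb Z/2$, each summand is either trivial or the unique twisted bundle, and $w_2$ distinguishes the two. If one summand is twisted, then sliding the untwisted handles over it makes all summands twisted. Hence $N$ is determined by $n$ and by whether it is spin. It is therefore diffeomorphic to $Y\times D^{d-4}$ with rounded corners, where $Y$ belongs to one of the two families above.

We check that $Y$ has an admissible metric with strictly convex boundary. This is clear for the second family. For the first, let $g$ be the Ricci-flat metric, solve $\Delta w=-1$ on $Y$ with $w|_{\partial Y}=0$, and put $g_\vv=\e^{2\vv w}g$. The formula for a conformal change in dimension four gives
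$$\Ric_{g_\vv}+2\vv\Hess_{g_\vv}w=\vv g+O(\vv^2).$$
For small $\vv>0$, this tensor is positive definite and the boundary is still strictly convex. Along a $g_\vv$-geodesic $\sigma$, the Hessian term is $2\vv(w\circ\sigma)''$, whose integral is bounded. So (R) holds.

Let $\phi:Y\to[0,1]$ be a smooth convex function of the distance to $\partial Y$ which equals $1$ on $\partial Y$ and vanishes outside a thin collar. By strict convexity of $\partial Y$, the function $\phi$ is convex on $Y$. Thus the domain
$$\{(p,y)\in Y\times\R^{d-4}:\ \phi(p)+|y|^2\le\tfrac12\},$$
with the product metric, has smooth convex boundary. It is $Y\times D^{d-4}$ with rounded corners. Along a complete geodesic in it, $y$ is affine and bounded, hence constant. Lemma \ref{L42}(1) shows that it satisfies (R).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Smale's theorem \cite[Theorem 8.1]{Mil}, a closed simply connected manifold of dimension $d\ge5$ has a handle decomposition, ordered by index, with one handle of index zero and none of index one. By Lemma \ref{L44}, the union of the handles of index at most two has an admissible metric. Attach the remaining handles one at a time and apply Proposition \ref{P41} at each step.
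\end{proof}

\section{Proof of Theorem \ref{T1}}

Clearly (4) implies (3). Applying \eqref{LS} to $1+\vv F$ and letting $\vv\to0$ shows that (3) implies (2).

\medskip
{\bf (1) implies (4).} The set of metrics satisfying (R) is invariant under scaling, and it is $C^2$-open by Lemma \ref{L42}(2). For $d\ge5$ it is non-empty by Theorem \ref{T3}. For $d=2,3$, the manifold is a sphere (by Perelman's solution of the Poincar\'e conjecture when $d=3$), and the round metric satisfies (R). Now apply Theorem \ref{T2}.

\medskip
{\bf (2) implies (1).} This implication is known (see e.g.\ \cite{CLW2}), and we give the short argument. Let $d_\infty$ be the uniform distance on $L_oM$. For a fixed loop $\sigma$, the function $d_\infty(\cdot,\sigma)$ is a countable supremum of the functions $\gamma\mapsto{\rm dist}(\gamma_t,\sigma_t)$, which lie in $\D(\E)$ with gradient of norm at most $1$. A function $F$ with Lipschitz constant $L$ for $d_\infty$ is the infimum of $F(\sigma)+Ld_\infty(\cdot,\sigma)$ over a countable dense set of $\sigma$. Gradient bounds are preserved by finite maxima and minima and by $L^2$-limits. Hence $F\in\D(\E)$ and $|DF|\le L$.

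Let $A$ be the set of null-homotopic loops. Two loops at distance less than the injectivity radius are homotopic, so $1_A$ is Lipschitz and belongs to $\D(\E)$. From $D1_A=D(1_A^2)=2\cdot1_AD1_A$ we get $D1_A=0$. If $M$ is not simply connected, then $A$ and its complement are non-empty open sets. As $\mu$ has full support, $0<\mu(A)<1$, and \eqref{P} fails for $1_A$. \qed

\paragraph{Remark 5.1.} Non-negative curvature does not imply \eqref{DLS}. Let $M$ be a convex surface containing the flat cylinder $(\R/\mathbb Z)\times[-2,2]$, with height coordinate $z$ and $z(o)=0$. Let $A_n$ be the set of loops which stay in $\{|z|<1\}$ and wind $n$ times around the cylinder, and put
$$F_n=1_{A_n}\big(1-\max_t|z(\gamma_t)|\big).$$
This function has Lipschitz constant at most $2$ and vanishes off $A_n$, so $\E(F_n,F_n)\le4\mu(A_n)$. Conditionally on staying in $\{|z|<1\}$, the two coordinates of the bridge are independent. Hence $\mu(F_n^2)=c\mu(A_n)$ with $c>0$ independent of $n$. But the Jensen inequality gives $\Ent_\mu(F_n^2)\ge\mu(F_n^2)\log(1/\mu(A_n))$, and $0<\mu(A_n)\to0$.

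\begin{thebibliography}{99}

\bibitem{A96} S. Aida, \emph{Logarithmic Sobolev inequalities on loop spaces over compact Riemannian manifolds,} in: Stochastic Analysis and Applications (Powys, 1995), World Scientific, 1996, 1--19.

\bibitem{A98} S. Aida, \emph{Uniform positivity improving property, Sobolev inequalities, and spectral gaps,} J. Funct. Anal. 158 (1998), 152--185.

\bibitem{A15} S. Aida, \emph{Asymptotics of spectral gaps on loop spaces over a class of Riemannian manifolds,} J. Funct. Anal. 269 (2015), 3714--3764.

\bibitem{Am} W. Ambrose, \emph{A theorem of Myers,} Duke Math. J. 24 (1957), 345--348.

\bibitem{Bi} J.-M. Bismut, \emph{Large Deviations and the Malliavin Calculus,} Birkh\"auser, Boston, 1984.

\bibitem{Bu} B. L. Burdick, \emph{Metrics of positive Ricci curvature on the connected sums of products with arbitrarily many spheres,} Ann. Global Anal. Geom. 58 (2020), 433--476.

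\bibitem{CLW1} X. Chen, X.-M. Li, B. Wu, \emph{A Poincar\'e inequality on loop spaces,} J. Funct. Anal. 259 (2010), 1421--1442.

\bibitem{CLW2} X. Chen, X.-M. Li, B. Wu, \emph{A concrete estimate for the weak Poincar\'e inequality on loop space,} Probab. Theory Related Fields 151 (2011), 559--590.

\bibitem{Dr} B. K. Driver, \emph{A Cameron--Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold,} J. Funct. Anal. 110 (1992), 272--376.

\bibitem{DL} B. K. Driver, T. Lohrenz, \emph{Logarithmic Sobolev inequalities for pinned loop groups,} J. Funct. Anal. 140 (1996), 381--448.

\bibitem{DR} B. K. Driver, M. R\"ockner, \emph{Construction of diffusions on path and loop spaces of compact Riemannian manifolds,} C. R. Acad. Sci. Paris S\'er. I 315 (1992), 603--608.

\bibitem{E} A. Eberle, \emph{Absence of spectral gaps on a class of loop spaces,} J. Math. Pures Appl. 81 (2002), 915--955.

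\bibitem{FM} S. Fang, P. Malliavin, \emph{Stochastic analysis on the path space of a Riemannian manifold I,} J. Funct. Anal. 118 (1993), 249--274.

\bibitem{Fo} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes,} Lecture Notes in Control and Inform. Sci. 69, Springer, 1985, 156--163.

\bibitem{GH} G. W. Gibbons, S. W. Hawking, \emph{Gravitational multi-instantons,} Phys. Lett. B 78 (1978), 430--432.

\bibitem{GM} F.-Z. Gong, Z.-M. Ma, \emph{The log-Sobolev inequality on loop space over a compact Riemannian manifold,} J. Funct. Anal. 157 (1998), 599--623.

\bibitem{GL} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature,} Ann. of Math. 111 (1980), 423--434.

\bibitem{G91} L. Gross, \emph{Logarithmic Sobolev inequalities on loop groups,} J. Funct. Anal. 102 (1991), 268--313.

\bibitem{G93} L. Gross, \emph{Uniqueness of ground states for Schr\"odinger operators over loop groups,} J. Funct. Anal. 112 (1993), 373--441.

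\bibitem{Hi} N. Hitchin, \emph{Harmonic spinors,} Adv. Math. 14 (1974), 1--55.

\bibitem{Hs} E. P. Hsu, \emph{Stochastic Analysis on Manifolds,} Amer. Math. Soc., Providence, 2002.

\bibitem{Kr} P. B. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients,} J. Differential Geom. 29 (1989), 665--683.

\bibitem{Le} J. Lehec, \emph{Representation formula for the entropy and functional inequalities,} Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 885--899.

\bibitem{Mi} L. Miclo, \emph{On hyperboundedness and spectrum of Markov operators,} Invent. Math. 200 (2015), 311--343.

\bibitem{Mil} J. Milnor, \emph{Lectures on the $h$-Cobordism Theorem,} Princeton Univ. Press, 1965.

\bibitem{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers,} in: Comparison Geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 157--163.

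\bibitem{RT} P. Reiser, F. Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature,} preprint, 2024.

\bibitem{Ro} O. S. Rothaus, \emph{Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities,} J. Funct. Anal. 64 (1985), 296--313.

\bibitem{W} F.-Y. Wang, \emph{Criteria of spectral gap for Markov operators,} J. Funct. Anal. 266 (2014), 2137--2152; arXiv:1305.4460.

\end{thebibliography}
\end{document}
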